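# Every dense exponential random graph model can be sampled exactly in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dense exponential random graph model has an exact sampler running in expected polynomial time, and a fully polynomial randomized approximation scheme for its partition function. The coefficients may have any signs, and critical points and phase coexistence are allowed. The proof rests on a structure theorem: every maximizer of the Chatterjee–Diaconis variational problem is a stochastic block model with finitely many blocks.

## 1. Introduction

Fix integers $r\ge2$ and $B\ge1$. The dense exponential random graph model (ERGM) is the distribution on simple graphs $G$ on $[n]$ given by

$$\pi(G)=\frac{e^{H(G)}}{Z},\qquad H(G)=\sum_F\beta_F\,n^{2-v(F)}\operatorname{inj}(F,G),\qquad |\beta_F|\le B.$$

Here $F$ ranges over graphs with at most $r$ vertices, and $\operatorname{inj}$ counts injective homomorphisms. The coefficients may depend on $n$, so models written with homomorphism densities or induced counts are included.

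Let $h(p)=-p\log p-(1-p)\log(1-p)$, and let $t(F,W)$ be the homomorphism density of $F$ in a graphon $W$. Put

$$\mathcal F_\beta(W)=\sum_F\beta_F\,t(F,W)+\tfrac12\iint h(W).$$

Chatterjee and Diaconis [9, Theorems 3.1 and 3.2] proved that, for fixed $\beta$, $n^{-2}\log Z\to\max\mathcal F_\beta$. They also proved that the set of maximizers is compact in cut distance, and that $G$ lies in any fixed neighbourhood of it with probability $1-O(e^{-cn^2})$.

### Previous work

**Sampling.** Paulin, Jasra and Thiery [19] showed that a sequential Monte Carlo sampler overcomes the first-order phase transition of the three-colour mean-field Potts model. They proposed ERGMs as the next target.

Call an ERGM *ferromagnetic* if all coefficients except that of the single edge are nonnegative. For such models, Bhamidi, Bresler and Sly [5] proved that Glauber dynamics mixes rapidly at high temperature, and that local chains need exponential time at low temperature.

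The strongest general result we know is due to Bresler, Nagaraj and Nichani [6]. They sample ferromagnetic models whose maximizer is unique and nondegenerate. They exclude critical points, need the phase weights as input at coexistence, and leave estimation of $Z$ open. The ferromagnetic two-star model is an Ising model and is covered by [14]. For arbitrary signs, Dobrushin's condition handles small coefficients. In general, [10] approximates $\log Z$ with additive error $O(n^{2-c})$.

**Structure.** A *step graphon* is one that is constant on the products of the parts of a finite partition. Ferromagnetic maximizers are constant [9]. Eldan and Gross [11] approximate general ERGMs by mixtures of block models, with the number of blocks depending on the accuracy.

Radin, Ren and Sadun [20] conjectured that entropy maximizers under subgraph density constraints are step graphons. This is known for star constraints [15] and in parts of the edge–triangle model, for example [21]. See [17] for upper tails. A preprint of Alvarado, Ramon and Wang [1] treats almost all constraint values under regularity assumptions, and its conclusion about all optimizers uses an isolation hypothesis.

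### Results

**Theorem A.** *For every $r$ and $B$ there are randomized algorithms which, given $n$ and rational coefficients with $|\beta_F|\le B$, do the following.*

1. *Output a graph with law exactly $\pi$, in expected time polynomial in $n$ and the bit length of $\beta$.*
2. *Given also $\delta\in(0,1)$, output a number in $[(1-\delta)Z,(1+\delta)Z]$ with probability at least $3/4$, in time polynomial in $n$, $1/\delta$ and the bit length of $\beta$.*

**Theorem B.** *For every real $\beta$, every maximizer of $\mathcal F_\beta$ is a step graphon.*

**Corollary C.** *Let $s(\tau)$ be the maximum of $\frac12\iint h(W)$ subject to finitely many constraints $t(F_i,W)=\tau_i$. Suppose that $s(\tau')\le s(\tau)+b\cdot(\tau'-\tau)+C|\tau'-\tau|^2$ for some $b,C$ and all feasible $\tau'$ near $\tau$. (This holds wherever $s$ is $C^2$.) Then every constrained maximizer at $\tau$ is a step graphon.*

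*Proof.* Since $s$ is bounded, the inequality holds globally after increasing $C$. A constrained maximizer then maximizes $\frac12\iint h(W)-b\cdot t(W)-C|t(W)-\tau|^2$, where $t(W)=(t(F_i,W))_i$. Products of densities are densities of disjoint unions, so Theorem B applies. ∎

The degree of the polynomial in Theorem A depends on $r$ and $B$. It is very large, and our compactness argument gives no explicit value. The algorithm is a sequential importance sampler, but it is not the interpolation proposed in [19].

Section 2 proves Theorem B. Section 3 deduces that the vertices of a typical graph fall into boundedly many clusters of polynomially small radius. Section 4 decomposes $\pi$ into components with locally concave mean-field functionals. Section 5 samples a component one edge at a time. Section 6 uses the clustering to choose the component.

Throughout, $\sigma(z)=e^z/(1+e^z)$.

## 2. Maximizers are step graphons

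Second-order optimality makes a certain kernel positive semidefinite on the rows of a maximizer. If there were infinitely many rows, positivity would extend to a complex analytic set of positive dimension. We show that this contradicts the maximum principle.

### 2.1 Tools from complex analysis

Complex spaces are reduced, and analytic subsets are closed. We use these standard facts [13]:

- the common zero set of any family of holomorphic functions is analytic;
- the identity and maximum principles hold on irreducible spaces;
- proper holomorphic images of analytic sets are analytic (Remmert), and analytic subsets of $\mathbb P^k$ are algebraic (Chow);
- a holomorphically convex and holomorphically separable space is Stein, and its analytic subsets are cut out by global holomorphic functions.

Call a closed subset of a complex Banach space *tame* if its closed bounded subsets are compact and it is locally an analytic subset of a finite-dimensional complex submanifold. Linear functionals show that a tame set is Stein. The local condition holds for the solutions of $f=\Gamma(f)$ whenever $\Gamma$ is holomorphic with compact derivative. Indeed, $I-D\Gamma$ is Fredholm, so the implicit function theorem solves all but finitely many of the equations.

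We also use Schottky's theorem. Let $U$ be a connected complex space, let $K\subset U$ be compact, and let $a\ne b$. Then there is $C$ such that every holomorphic $F:U\to\mathbb C\setminus\{a,b\}$ satisfies

$$1+|F(x)|\le C(1+|F(x')|)^C\qquad(x,x'\in K).\tag{1}$$

This follows from the classical statement for a disc by resolving singularities and chaining finitely many balls.

### 2.2 Optimality conditions

Let $W$ be a graphon with rows $W_x=W(x,\cdot)$, and let $f,g$ be complex $L^2$ functions.

For a vertex $i$ of $F$, define $t_i(F;f)$ from the integral for $t(F,W)$ by replacing $W(x_i,\cdot)$ with $f$ and omitting the integration over $x_i$. For distinct $i,j$, define $t_{ij}(F;f,g)$ similarly, using $f$ at $i$ and $g$ at $j$, and omitting the edge $ij$ if it is present. With $(i,j)$ ranging over ordered pairs of distinct vertices, set

$$T=\sum_F\beta_F\sum_i t_i,\qquad \theta=\sum_F\beta_F\sum_{ij\in E(F)}t_{ij},\qquad \psi=\sum_F\beta_F\sum_{ij\notin E(F)}t_{ij}.$$

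These are continuous polynomials on $L^2$ or $L^2\times L^2$ with real coefficients, and $\theta,\psi$ are symmetric. Put $\Phi(f)(x)=\theta(f,W_x)$. Then $\Phi:L^2\to L^\infty$ is Lipschitz on bounded sets, and $DT(f)[v]=\int\Phi(f)v$.

Now let $W$ maximize $\mathcal F_\beta$. Since $h$ is concave, $W$ also maximizes the functional obtained by linearizing the densities at $W$. Hence

$$W(x,y)=\sigma(\theta(W_x,W_y))\quad\text{a.e.}\tag{2}$$

If $0\le f_l\le1$ and $f_l\to f$ weak-$*$, then the tensor powers of $f_l$ converge weak-$*$. So $\Phi(f_l)\to\Phi(f)$ pointwise and in $L^2$. Therefore the law $\mu$ of $W_x$ has compact support $X\subset L^2$, and every $f\in X$ satisfies $f=\sigma(\Phi f)$. We must show that $X$ is finite.

By (2), we may regard $W$ as a continuous graphon on $(X,\mu)$ with distinct rows. Identify $x\in X$ with $W_x\in C(X;\mathbb C)$. By Arzelà–Ascoli, $\Phi$ maps bounded subsets of $C(X;\mathbb C)$ to relatively compact sets. Define

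$$\mathcal S=\{f\in C(X;\mathbb C): f\,(1+e^{\Phi f})=e^{\Phi f}\}\supset X.$$

On $\mathcal S$ we have $(1-f)(1+e^{\Phi f})=1$. So $f=\sigma(\Phi f)$ omits $0$ and $1$, and $|1+e^{\Phi f}|$ is bounded below on bounded sets. It follows that $\mathcal S$ is tame.

Next replace $\mu$ by $\mu+s\nu$, where $\nu$ has bounded density and total mass zero. The second derivative of $\mathcal F_\beta$ at $s=0$ gives

$$\iint\big[W\theta+\psi+h(W)\big]\,d\nu\,d\nu=\iint\big[\log(1+e^\theta)+\psi\big]\,d\nu\,d\nu\le0.$$

By continuity, this also holds for finitely supported $\nu$ of mass zero. Schoenberg's theorem says that $e^{-k}$ is positive semidefinite whenever $k$ is conditionally negative semidefinite. Hence

$$\kappa(f,g)=\frac{e^{-\psi(f,\bar g)}}{1+e^{\theta(f,\bar g)}}$$

is positive semidefinite on $X$.

Call $Y\subset\mathcal S$ *positive* if $\kappa$ is finite and positive semidefinite on $Y\times Y$. The next lemma is in the spirit of Calabi's continuation of positive kernels [7].

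**Lemma 1.** *$X$ is contained in a positive analytic subset $Y$ of $\mathcal S$.*

*Proof.* Since $\theta(f,\bar f)$ is real, $\kappa(f,f)$ is finite and continuous everywhere. The inequality $|\kappa(f,g)|^2\le\kappa(f,f)\kappa(g,g)$ therefore shows that the closure of a positive set is positive.

Put $Y_1=X$. For $R=2,3,\dots$, use Zorn's lemma to choose a maximal positive subset $Y_R\supset Y_{R-1}$ of $\mathcal S\cap\{\|f\|\le R\}$. Each $Y_R$ is compact. The union $Y$ is positive, and by maximality it meets the closed $R$-ball in $Y_R$. Thus $Y$ is closed.

Fix $f_0\in Y$ and $R>\max(1,\|f_0\|)$. Near $f_0$, the set $\mathcal S$ lies in a finite-dimensional manifold. Parametrize a small piece of this manifold, inside the open $R$-ball, by a polydisc $D_2$ of radius $2$ centred at $f_0$. Take the piece so small that $\kappa$ is finite on $D_2\times(D_2\cup Y_R)$.

For $z$ in the unit polydisc $D_1$, put $e(z)=(z^\alpha)_\alpha\in\ell^2$. By Cauchy's estimates, $\kappa(z,z')$ is a bounded sesquilinear form in $e(z),e(z')$. Likewise, for each $g\in Y_R$, $\kappa(z,g)$ is a bounded linear functional of $e(z)$.

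Let $\hat Y$ consist of those $z\in\mathcal S\cap D_1$ for which $e(z)$ lies in the closed span of $e(Y_R\cap D_1)$. This is an analytic set. Approximating each such $e(z)$ by finite linear combinations shows that $Y_R\cup\hat Y$ is positive. By maximality, $Y\cap D_1=\hat Y$. ∎

### 2.3 A finiteness lemma

The following argument adapts the method of Ax [2].

**Lemma 2.** *Let $\mathcal Z$ and $M$ be complex spaces, with $M$ irreducible. Let $(z,u):M\to\mathcal Z\times(\mathbb C\setminus\{0,1\})^k$ be holomorphic, and let $\mathcal V$ be the smallest analytic subset of $\mathcal Z\times\mathbb P^k$ containing its image. Let $\mu_i>0$, and let $P_1,\dots,P_k$ be polynomials in $u$ with coefficients holomorphic on $\mathcal Z$. Assume that*

1. *the forms $\omega_i=\dfrac{du_i}{u_i(1-u_i)}-dP_i$ vanish on $M$;*
2. *$\sum_i\mu_i\,du_i\wedge dP_i=0$ on $\mathcal V\cap(\mathcal Z\times\mathbb C^k)$.*

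*Then every point $(z^0,u^0)$ of the image with $0<\operatorname{Re}u_i^0<1$ for all $i$ is isolated in its fibre of $\mathcal V\to\mathcal Z$.*

*Proof.* The space $\mathcal V$ is irreducible. Every proper analytic subset of $\mathcal V$ has nowhere dense preimage in $M$. Choose a maximal family $(\omega_j)_{j\in J}$ that is generically linearly independent on $\mathcal V$.

We claim that meromorphic functions $a_j$ on $\mathcal V$ with $\sum_{j\in J}da_j\wedge\omega_j=0$ are constant. Wedging with all but one of the $\omega_j$ shows that each $da_j$ lies in their span. Work near the image of a generic point of $M$. There $\mathcal V$ is smooth, and the $\omega_j$ are differentials of independent functions $c_j$. Each $a_j$ is thus a function of $(c_l)_{l\in J}$. By assumption 1, $a_j$ is constant on an open subset of $M$. By minimality of $\mathcal V$, it is constant on $\mathcal V$.

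Write $\omega_i=\sum_{j\in J}\lambda_{ij}\omega_j$ with meromorphic $\lambda_{ij}$. All these forms are closed, so the claim shows that the $\lambda_{ij}$ are constant. Assumption 2 gives $\sum_i\mu_i\,du_i\wedge\omega_i=0$. By the claim again, each function $\sum_i\mu_i\lambda_{ij}u_i$ is constant on $\mathcal V$.

Suppose the fibre contains an irreducible projective curve through $u^0$. The relations $\omega_i=\sum_j\lambda_{ij}\omega_j$ hold on this curve, because their local primitives are constant on the germ of $\mathcal V$ at $(z^0,u^0)$.

Some $u_i$ is nonconstant on the curve, so it vanishes at a point $q$ of the normalization. Let $m_i$ be the order of $u_i/(1-u_i)$ at $q$. Then $m\ne0$. Exact forms have no residues, so $m_i=\sum_j\lambda_{ij}m_j$. Therefore $\sum_i\mu_im_iu_i$ is constant on the curve.

At $q$ we have $u_i=0$ when $m_i>0$, and $u_i=1$ when $m_i<0$. Hence, on the whole curve,

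$$\sum_{m_i>0}\mu_im_iu_i+\sum_{m_i<0}\mu_i|m_i|(1-u_i)=0.$$

The left side has positive real part at $u^0$, a contradiction. ∎

**Corollary 3.** *For a step graphon with $k$ parts, every real solution of $u=\sigma(\Phi u)$ among functions constant on the parts is an isolated solution in $\mathbb C^k$.*

*Proof.* Otherwise apply Lemma 2 to a positive-dimensional local component of the solution set. Take $\mathcal Z$ to be a point, $\mu_i$ the masses of the parts, and $P_i=\mu_i^{-1}\partial_iT$. ∎

### 2.4 Proof of Theorem B

Suppose $X$ is infinite. Then an accumulation point of $X$ lies on an irreducible component $M$ of $Y$ of positive dimension.

The compact set $X$ meets finitely many connected components $U_j$ of $Y$. The sets $X_j=X\cap U_j$ are open and closed in $X$, and have masses $\mu_j>0$. Call $j$ *flat* if every $f\in M$ is constant on $X_j$, and let $X'$ be the union of the other $X_j$.

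Write $f\in M$ as $(u,g)$, where $u\in\mathbb C^k$ lists its values on the flat parts and $g=f|_{X'}$. Put

$$\vartheta=\Phi(f)|_{X'}=\sum_\alpha u^\alpha c_\alpha(g).\tag{3}$$

This is a finite sum. The $c_\alpha$ are polynomial maps that send bounded sets to relatively compact sets.

**Step 1: controlling $u$ by $g$.** Let $\rho$ be the largest rank of the family $(c_\alpha(g))_\alpha$ on $M$. Choose members $c_1,\dots,c_\rho$ and points $y_1,\dots,y_\rho\in X'$ such that $\Delta(g)=\det(c_i(g)(y_l))$ is not identically zero on $M$. An empty determinant is $1$.

Let $\mathcal Z$ be the set of triples $(g,\vartheta,s)\in C(X')\times C(X')\times\mathbb C$ satisfying

$$g(1+e^\vartheta)=e^\vartheta,\qquad s\Delta(g)=1,\qquad \vartheta=\sum_{i\le\rho}t_ic_i(g).$$

Here the $t_i$ are obtained by Cramer's rule from the last equation evaluated at the points $y_l$. They are polynomials in $(g,\vartheta,s)$. Locally, $g$ and $s$ are holomorphic functions of $\vartheta$, and $\vartheta$ solves a compact fixed-point equation. As for $\mathcal S$, it follows that $\mathcal Z$ is tame, and hence Stein.

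The map $z=(g,\vartheta,1/\Delta(g))$ sends the irreducible space $M^\circ=M\setminus\{\Delta=0\}$ into $\mathcal Z$. Apply Lemma 2 to $(z,u)$, with $P_j=\mu_j^{-1}\int_{X_j}\Phi(u,g)\,d\mu$. Assumption 1 follows from $f=\sigma(\Phi f)$. Identity (3) holds on $\mathcal V$ by minimality, so on $\mathcal V$

$$dT=\sum_j\mu_jP_j\,du_j+\int_{X'}\vartheta\,d(\sigma(\vartheta))\,d\mu.$$

The last one-form is closed, which gives assumption 2.

Since $M$ contains a real row, $M^\circ$ has a point with $0<\operatorname{Re}u_j<1$ for all $j$. Its image is therefore isolated in its fibre. This has two consequences.

First, $z$ is not constant on $M^\circ$, since $(z,u)$ is injective.

Second, the projection of $\mathcal V$ to $\mathcal Z$ has the same dimension as $\mathcal V$. Let $A$ be the projection of the part of $\mathcal V$ at $u=\infty$. Then $A$ is analytic of smaller dimension, so by minimality of $\mathcal V$ it does not contain $z(M^\circ)$. Choose a holomorphic function $\chi$ on $\mathcal Z$ that vanishes on $A$ but not on all of $z(M^\circ)$. By compactness of $\mathbb P^k$,

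$$u\text{ is bounded on every subset of }M^\circ\text{ on which }z\text{ and }1/\chi(z)\text{ are bounded.}\tag{4}$$

**Step 2: controlling $g$.** Let $\Lambda=\pi i(2\mathbb Z+1)$ be the set of poles of $\sigma$. For $f\in M$, positivity of $Y$ implies that the antiholomorphic function $f'\mapsto\theta(f,\overline{f'})$ on $U_j$ omits $\Lambda$. For non-flat $j$, its restriction to $X_j$ is $\vartheta$.

For each non-flat $j$, choose $x_j,x_j'\in X_j$ such that $\vartheta(x_j)-\vartheta(x_j')$ is not identically zero on $M$. Put

$$d_j=\min\{1,\operatorname{dist}(\vartheta(x_j),\Lambda)\},\qquad b_j=1+|\vartheta(x_j)|.$$

Apply (1) to $\vartheta$, and to $1/(\vartheta-\zeta)$ for $\zeta\in\Lambda$. The latter functions omit $\pm1/(2\pi i)$. We obtain, uniformly on $M$,

$$1+\sup_{X_j}|g|\le Cd_j^{-C},\qquad |\vartheta(x_j)-\vartheta(x_j')|\le Cd_j^{1/C}b_j^C.\tag{5}$$

For positive integers $a,a'$, define

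$$\Xi=\Delta(g)\prod_{j\text{ non-flat}}\frac{(\vartheta(x_j)-\vartheta(x_j'))^a}{\prod_{l=1}^{a'}\big(\vartheta(x_j)-(2l+1)\pi i\big)}.$$

This function is holomorphic on $M$ and not identically zero. The $j$th denominator has modulus at least $c\,d_jb_j^{a'}$, and $\Delta$ is a polynomial. Taking first $a$ and then $a'$ large, (5) gives

$$|\Xi|\le C\prod_j d_j/b_j,\qquad |\Xi|\le C|\Delta|.$$

So $\Xi$ is bounded. By (1) and (5), $z$ is bounded on $\{|\Xi|\ge t\}$ for every $t>0$.

**Step 3: the contradiction.** Let $\varphi$ be a holomorphic function on $\mathcal Z$. Pick $f_0\in M^\circ$ with $\Xi\chi\ne0$, and put $t=|\Xi(f_0)|/2$. The functions $\chi$ and $\varphi$ are bounded on $\{|\Xi|\ge t\}$, because $\mathcal Z$ is tame.

For large $N$, the modulus of $\Xi^N\chi e^\varphi$ on $\{|\Xi|=t\}$ is thus smaller than its value at $f_0$. By (4), the part of $\{|\Xi|\ge t\}$ where this modulus is at least its value at $f_0$ is closed and bounded, hence compact. The modulus therefore has a local maximum on $M^\circ$, and $\Xi^N\chi e^\varphi$ is a nonzero constant.

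Comparing with the case $\varphi=0$ shows that $\varphi\circ z$ is constant. Since $\varphi$ was arbitrary, $z$ is constant, contradicting Step 1. ∎

## 3. The vertices form boundedly many clusters

From now on, constants depend only on $r$ and $B$ unless stated otherwise, and $n$ is large. Bounded $n$ is handled by enumeration. Of the notation of Section 2 we keep only $\Phi$.

**Lemma 4.** *Let $W^*$ be a step graphon and $\beta^*$ a coefficient vector. There are $L,C,\alpha,t_0>0$, depending on them, with the following property. If $|\beta-\beta^*|$ and $\|W-W^*\|_\square$ are small enough and $0<t<t_0$, then the set*

$$\{f:0\le f\le1,\ \|f-\sigma(\Phi f)\|_2\le t\}$$

*is covered by $L$ balls of $L^2$ radius $Ct^\alpha$. Here $\Phi$ is built from $(\beta,W)$.*

*Proof.* On a thin tube $\{\|f\|_2<3,\ \|\operatorname{Im}f\|_2<c\}$ we have $|\operatorname{Im}\Phi f|\le1$. So $\sigma\circ\Phi$ is bounded and holomorphic there.

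It converges to $\sigma\circ\Phi^*$ in $L^2$, uniformly on the tube, as $(\beta,W)\to(\beta^*,W^*)$. To see this, pair $(\Phi-\Phi^*)f$ with a unit vector, and truncate both this vector and $f$ at height $R$. Truncation changes each by $O(1/R)$ in $L^1$, and so changes the pairing by $O(1/R)$. The counting lemma bounds the remaining pairing by $O(R^r)(\|W-W^*\|_\square+|\beta-\beta^*|)$.

Write $f=a+b$, where $a=Qf\in\mathbb C^k$ is the projection onto functions constant on the parts of $W^*$. Then $\sigma(\Phi^*f)=\sigma(\Phi^*a)$ is constant on the parts. Hence $(I-Q)\sigma(\Phi(a+b))$ is uniformly small. By Cauchy's estimates, it is a $\frac12$-contraction in $b$ on a small ball, for $a$ in a fixed complex neighbourhood of $[0,1]^k$.

Let $b(a)$ be its holomorphic fixed point, and set $\gamma(a)=a-Q\sigma(\Phi(a+b(a)))$. Every $f$ in our set satisfies $\|b-b(a)\|_2\le2t$ and $\gamma(a)=O(t)$.

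The map $\gamma$ is uniformly close to $\gamma^*(a)=a-\sigma(\Phi^*a)$. By Corollary 3, $\gamma^*$ has finitely many zeros in $[0,1]^k$, each isolated in $\mathbb C^k$. So $a$ lies in a small ball around one of them, of multiplicity $q$ say.

By Rouché's theorem for holomorphic maps, for all small $\zeta$ the equation $\gamma=\zeta$ has exactly $q$ solutions $a^{(l)}(\zeta)$ in this ball, counted with multiplicity. The coefficients of the polynomial $\prod_l(\xi-a_i^{(l)}(\zeta))$ in $\xi$ are bounded and holomorphic in $\zeta$, hence uniformly Lipschitz near $0$. Taking $\zeta=\gamma(a)$ gives

$$\prod_l|a_i-a^{(l)}_i(0)|=O(t).$$

Thus each coordinate of $a$ is within $O(t^{1/q})$ of one of $q$ numbers. Since $b(a)$ is Lipschitz, the lemma follows. ∎

Extend $H$ multilinearly to vectors indexed by pairs of vertices. For $G\sim\pi$, let $p_{vw}=\sigma(\partial_{vw}H(G))$ be the conditional probability of the edge $vw$ given the other pairs. Put $p_{vv}=0$.

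We need a concentration bound, proved by the method of Chatterjee [8]. Fix $v$. Let $a_w(G)=O(1)$ be functions that change by $O(1/n)$ when one pair at $v$ is flipped. Then $\Sigma=\sum_{w\ne v}a_w(G_{vw}-p_{vw})$ satisfies

$$\pi(|\Sigma|>n^{2/3})\le2e^{-cn^{1/3}}.\tag{6}$$

Indeed, flipping $vw$ changes $\Sigma$ by $O(1)$. So for $|t|\le1$ it changes $a_we^{t\Sigma}$ by $O(|t|+1/n)e^{t\Sigma}$. Also, $G_{vw}-p_{vw}$ is orthogonal to every function of the other pairs. Hence $|\mathbb E\,\Sigma e^{t\Sigma}|\le C(n|t|+1)\,\mathbb E\,e^{t\Sigma}$. Integrating and applying Chernoff's bound gives (6).

**Proposition 5.** *There are $L$ and $\alpha\in(0,1/3)$ such that, with probability $1-e^{-\Omega(n^{1/3})}$, the rows $p_v$ lie in $L$ balls of radius $n^{-\alpha}$ in $L^2$ of the uniform measure on $[n]$.*

*Proof.* Build $\Phi$ from $\beta$ and the graphon of $G$. For $w\ne v$ we have $p_{vw}=\sigma(\Phi(G_v)(w))+O(1/n)$. For $x\ne v$, telescoping writes $n\big(\Phi(G_v)(x)-\Phi(p_v)(x)\big)$ as a sum of the type in (6). So, with the stated probability, $\|p_v-\sigma(\Phi p_v)\|_2=O(n^{-1/3})$ for all $v$.

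Fix $\beta^*$. By Theorem B and compactness, finitely many neighbourhoods from Lemma 4 cover the maximizers of $\mathcal F_{\beta^*}$, up to relabelling. Under $\beta^*$, the graph lies in their union with probability $1-O(e^{-cn^2})$.

The same holds, with a smaller $c$, for all $\beta$ near $\beta^*$, because $H$ changes by $O(|\beta-\beta^*|n^2)$. Lemma 4 gives the claim for these $\beta$. Finally, cover the cube $|\beta_F|\le B$ by finitely many such neighbourhoods. ∎

## 4. Decomposing the measure

We identify vectors indexed by pairs with symmetric matrices with zero diagonal. We write $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. We use two elementary facts.

**Counting.** Consider an average, over maps $V(F)\to[n]$, of a product of edge and vertex factors bounded by $1$. Replacing one edge factor $M$ by $M'$ changes it by at most $\|M-M'\|/n$. To see this, fix the other vertices.

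**Cut bound.** If an $N\times N$ matrix $M$ has entries in $[-1,1]$, and $|f^\top Mg|\le\delta N^2$ for all $f,g\in[-1,1]^N$, then $\|M\|\le\delta^{1/4}N$. Indeed, $\operatorname{tr}(M^\top M)^2\le\delta N^4$.

We shall choose constants $\lambda,\eta$, and then a rational $\varepsilon\ll\eta$. The symbol $C_0$ denotes constants independent of $\eta$ and $\varepsilon$.

### 4.1 Anchors

Split $[n]$ into $O(\varepsilon^{-2})$ intervals of length at most $\varepsilon^2n$. Given $G$ and a set $S$ of *anchors*, colour each $v\notin S$ by its interval and its neighbourhood in $S$. The *classes* are the colour classes and the singletons of $S$. Let $\bar\Pi$ be the orthogonal projection onto vectors constant on classes.

**Lemma 6.** *There is $m=m(\varepsilon)$ such that every $G$ has a set $S$ with $|S|\le m$, $\|G(I-\bar\Pi)\|\le\varepsilon n$ and $\|(I-\bar\Pi)G\bar\Pi\|_F\le2\varepsilon n$.*

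*Proof.* This is the usual energy increment argument. Put $R=G(I-\bar\Pi)$. If $\|R\|>\varepsilon n$, then $\sum_s|RR_s|^2=\|RR^\top\|_F^2>\varepsilon^4n^4$, where $R_s$ is row $s$. For some $s$, the unit vector $u=R_s/|R_s|$ then has $|Gu|^2\ge\varepsilon^4n^2$. Adding the anchor $s$ raises $\|G\bar\Pi\|_F^2$ by at least this amount. So at most $\varepsilon^{-4}$ additions achieve the first inequality.

Next, by random sampling, the mean column of $G$ over any class is within $\varepsilon\sqrt n$ of an average of $\lceil\varepsilon^{-2}\rceil$ columns. Adding these anchors for every class gives a projection $\bar\Pi'$ with $\|(I-\bar\Pi')G\bar\Pi\|_F\le\varepsilon n$.

Alternating the two steps produces increasing projections $\bar\Pi_1,\bar\Pi_2,\dots$. Each satisfies the first inequality, and $\|G\bar\Pi_j\|_F^2\le a_{j+1}+\varepsilon^2n^2$, where $a_j=\|\bar\Pi_jG\bar\Pi_j\|_F^2\le n^2$. Some $j\le\varepsilon^{-2}+1$ has $a_{j+1}-a_j\le\varepsilon^2n^2$. For this $j$, the second inequality follows from Pythagoras. ∎

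Let $K$ bound the number of classes when $|S|\le m$. Call a class $C_a$ *large* if $|C_a|\ge\varepsilon^2n/K$. At most $\varepsilon^2n$ vertices lie in the other classes, and these include the anchors. Let $\Pi$ project onto the span of the indicators of the large classes. Define the seminorm

$$[M]=n^{-1}\max\{\|M(I-\Pi)\|,\ \|(I-\Pi)M\Pi\|_F\}.$$

It satisfies $[M]\le\|M\|_F/n$ and $[M]\le\sqrt K\|M\|/n$. By Lemma 6, every $G$ has a set $S$ with $|S|\le m$ and $[G]\le3\varepsilon$. Let $S(G)$ be the first such set in a fixed order. It is computable in polynomial time.

**Lemma 7.** *There are $\lambda,\eta>0$, independent of $\varepsilon\le\eta$, such that every $P$ with entries in $[0,1]$ and $[P]\le\eta$ satisfies*

$$\nabla^2H(P)[z,z]\le|z|^2+\lambda\|z\Pi\|_F^2\quad\text{for all }z.$$

*Proof.* The matrix $M=\Pi P\Pi$ has entries in $[0,1]$, and $\|P-M\|\le2\eta n$. The Hessian is a bounded linear combination of terms indexed by two distinct edges of some $F$.

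If the two edges share a vertex, the term is $n^{-1}\sum_u\sum_{v,w}z_{uv}z_{uw}t_u(v,w)$, with $t_u\in[0,1]$. Form $\tilde t_u$ from $t_u$ by three changes: allow non-injective maps, replace $P$ by $M$ on the edges avoiding the shared vertex, and set the result to zero unless $v,w$ lie in large classes. Then $\tilde t_u=\Pi\tilde t_u\Pi$ and $\|\tilde t_u\|\le n$. Counting and the cut bound give

$$\|t_u-\tilde t_u\|\le C_0(\eta+\varepsilon^2+1/n)^{1/4}n.$$

The term is therefore at most $C_0\eta^{1/4}|z|^2+\|z\Pi\|_F^2$ in absolute value.

If the two edges are disjoint, the term is $n^{-2}\sum z_{uv}z_{wx}t(uv,wx)$. The same argument applies to this $n^2\times n^2$ matrix, with $\Pi\otimes\Pi$ in place of $\Pi$ and with $P$ replaced on all other edges. Now take $\eta$ small and $\lambda$ a large integer. ∎

### 4.2 Labels

We add noisy observations of the degrees into the large classes. Auxiliary Gaussian variables are a standard way to cancel a low-rank interaction; see, for example, [16].

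For $v\notin S$ and a large class $C_a$, put $d_{va}(P)=\sum_{w\in C_a}P_{vw}$. Given an array $y=(y_{va})$, define the matrix $Y$ by $Y_{vw}=y_{va}/|C_a|$ for $v\notin S$ and $w\in C_a$, with all other entries zero.

A *label* $x$ consists of:

- a set $S$ with $|S|\le m$;
- values in $\{0,1\}$ on the pairs meeting $S$, which determine the classes;
- integers $y_{va}\in[-n,2n]$ with $\|(I-\Pi)Y\|_F\le4\varepsilon n$.

Define

$$H_x(P)=H(P)-\sum_{v,a}\frac{\lambda}{2|C_a|}\Big[(d_{va}(P)-y_{va})^2+\sum_{w\in C_a}P_{vw}(1-P_{vw})\Big],$$

$$N_x=\prod_{v,a}\ \sum_{j\in\mathbb Z,\ |j|\le n^{2/3}}e^{-\lambda j^2/(2|C_a|)}.$$

The last sum in $H_x$ vanishes on graphs and makes $H_x$ multilinear. By Lemma 7, on the coordinates not meeting $S$,

$$\nabla^2H_x(P)\preceq2I\qquad\text{whenever }[P]\le\eta.\tag{7}$$

Say that $G$ *extends* $x$ if it has the prescribed values on the pairs meeting $S$. Call $(x,G)$ *compatible* if, in addition, $S=S(G)$ and $|y_{va}-d_{va}(G)|\le n^{2/3}$ for all $v,a$. These conditions imply $\|Y-G\Pi\|_F=o(n)$, so the restrictions on $y$ in a label hold automatically. Consequently, for every graph $G$,

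$$\sum_{x\text{ compatible with }G}e^{H_x(G)}/N_x=e^{H(G)}.\tag{8}$$

### 4.3 States

Order the pairs not meeting $S$ lexicographically. A *state* is a label together with $\{0,1\}$ values on an initial segment of this order. The pairs without values are *free*, and the others are *pinned*. The *root* has an empty initial segment. The two *children* of a state assign a value to the next pair.

A *solution* of a state is a vector $P$ that agrees with the pinned values, has $[P]<\eta$, and satisfies $P_f=\sigma(\partial_fH_x(P))$ for all free $f$.

Put $\mathcal G(P)=H_x(P)+\sum_fh(P_f)$. Consider the convex set of $[0,1]$-valued $P$ that agree with the pinned values and have $[P]\le\eta$. By (7) and $h''\le-4$, the Hessian of $\mathcal G$ is at most $-2I$ on this set. A solution is therefore the unique maximizer of $\mathcal G$ there.

**Lemma 8.** *Let $\varepsilon$ be small enough. Allow real $y_{va}\in[-3n,3n]$ with $\|(I-\Pi)Y\|_F\le5\varepsilon n$. If the pinned values of a state agree with a graph $G$ having $[G]\le3\varepsilon$, then the state has a solution with $[P]\le\eta/4$. In particular, this holds at the root.*

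*Proof.* Let $P$ maximize $\mathcal G$ on the convex set above. Let $U$ be the union of the large classes in the intervals after the one containing the current row. Pairs inside $U$ are free. Apart from the pairs meeting a set of at most $2\varepsilon^2n$ vertices, all other pairs are pinned.

Form $\tilde P$ by averaging $P$ over each product of classes inside $U$, keeping the diagonal zero. Let $1_U$ be the coordinate projection, which commutes with $\Pi$. Up to an error of Frobenius norm at most $3\varepsilon n$, the matrix $\tilde P$ is the sum of $G-1_UG1_U$ and a matrix of the form $\Pi M\Pi$. Hence $[\tilde P]\le9\varepsilon\le\eta$.

Put $z=P-\tilde P$, so that $\Pi z\Pi=0$. Strong concavity and maximality of $P$ give $|z|^2\le D\mathcal G(\tilde P)[z]$. We bound the three parts of this derivative.

The entropy contributes zero, because $\tilde P$ is constant on each block and $z$ has zero block sums. (If a block average is $0$ or $1$, then $z$ vanishes on that block.)

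By counting, replacing $\tilde P$ with $\Pi\tilde P\Pi$ and allowing non-injective maps changes $DH(\tilde P)[z]$ by at most $C_0\varepsilon n^2$. The resulting expression is zero, again because of the zero block sums.

The penalty contributes $O(n)$ plus

$$-\lambda\langle\tilde P\Pi-Y,z\rangle_F=-\lambda\langle(I-\Pi)(\tilde P\Pi-Y),z\rangle_F\le C_0\varepsilon n^2.$$

Thus $[P]\le9\varepsilon+C_0\sqrt\varepsilon\le\eta/4$. The seminorm constraint is inactive, so maximizing in each free coordinate gives the equations of a solution. For the root, take the graph $G$ with no edges outside the pairs meeting $S$. ∎

## 5. Sampling a component

For a nonempty list $I$ of pairs covering $s$ vertices, put $w(I)=n^{2-s}$. For any pair $g$,

$$w(I,g)\,w(I',g)\le w(I,I',g),\qquad \sum_gw(I,g)=O(w(I)).\tag{9}$$

The derivatives $T_I=\partial_IH_x(P)$ are $O(w(I))$ for bounded $P$, real or complex. They vanish if $I$ repeats a pair.

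On the free pairs, put $D=\operatorname{diag}(P_f(1-P_f))$ and $J=\nabla^2H_x(P)$.

**Lemma 9.** *If $P$ has entries in $[0,1]$ and $[P]\le\eta$, then $\det(I-DJ)>0$ and $\big((I-DJ)^{-1}\big)_{ef}=O(w(e,f))$.*

*Proof.* Put $X=D^{1/2}JD^{1/2}$. By (7), $I-X\succeq I/2$, which gives positivity of the determinant.

Let $X_v$ be the principal submatrix on the pairs containing $v$. The identity

$$(I-X_v)^{-1}=I+X_v+X_v(I-X_v)^{-1}X_v$$

and Cauchy–Schwarz show that $(I-X_v)^{-1}-I$ has entries $O(1/n)$.

Suppose $(I-X)z=b$, and write $z^v,b^v$ for the restrictions to pairs containing $v$. Solving the equations for these pairs gives $\|z^v\|_1\le C\|b^v\|_1+C\|z\|_1/n$. Substituting into $z=b+Xz$ gives

$$|z_{uv}|\le|b_{uv}|+\frac Cn\big(\|b^u\|_1+\|b^v\|_1\big)+\frac C{n^2}\|z\|_1.\tag{10}$$

If $\|b\|_\infty\le1$, then $\|z\|_1\le n|z|\le2n^2$, so (10) gives $\|z\|_\infty=O(1)$. By symmetry, $(I-X)^{-1}$ is also bounded on $\ell^1$. Applying (10) to a coordinate vector now gives $\big((I-X)^{-1}\big)_{ef}=O(w(e,f))$. Finally, use (9) and the identity $(I-DJ)^{-1}=I+D^{1/2}(I-X)^{-1}D^{1/2}J$. ∎

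For a state with solution $P$, define its *value* by

$$\Psi=\mathcal G(P)-\tfrac12\log\det(I-DJ)+\tfrac12\sum_{\{f,g,g'\}}T_{f,g,g'}^2D_fD_gD_{g'},$$

where the sum is over triangles of free pairs. At a terminal state $G$, we have $\Psi=H_x(G)$.

**Lemma 10.** *Suppose a nonterminal state has a solution with $[P]\le\eta/2$. Then both children have solutions, and their values satisfy*

$$e^{\Psi_0}+e^{\Psi_1}=e^\Psi\,(1+O(n^{-2})).$$

*If a child is chosen with probability proportional to $e^{\Psi_s}$, then the increment of the solution has $\ell^1$ norm $O(1)$, and its mean has $\ell^1$ norm $O(1/n)$.*

*Proof.* Let $e$ be the next pair, and put $p_*=P_e$. Pin $P_e$ to a real value $p$, and continue the solution $P(p)$ of the other equations by the implicit function theorem. Dots denote derivatives in $p$. In this proof, $A=DJ$ and $R=(I-A)^{-1}$ are indexed by the free pairs other than $e$.

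*Derivatives of the solution.* We have $\dot P_e=1$, and $\dot P_f=(RDJ_{\cdot e})_f=O(w(e,f))$ for $f\ne e$. Hence $\|\dot P\|_1=O(1)$ and $[P(p)]\le\eta/2+O(1/n)$. The path therefore extends to all of $[0,1]$, and its endpoints solve the children.

Since $\dot P_f=O(1/n)$ for $f\ne e$, the chain rule and (9) give

$$\dot T_I=T_{I,e}+O(w(I)/n),\qquad \dot T_I=O(w(I,e)).$$

Also $\sum_{g,g'}T_{I,g,g'}\dot P_g\dot P_{g'}=O(w(I,e)/n)$, because the term with $g=g'=e$ vanishes. Differentiating $P_f=\sigma(T_f)$ twice and applying Lemma 9 gives

$$\ddot P_f=O(w(e,f)/n),\qquad \ddot T_I=O(w(I,e)/n).$$

For $f\neq e$, the derivatives of $D_f$ obey the same bounds as those of $P_f$.

Let $\phi(p)$, $\ell(p)$ and $\Theta(p)$ be the three terms of $\Psi$ along the path, with $e$ excluded from the entropy, the determinant and the triangles. Then $\Psi_s=(\phi+\ell+\Theta)(s)$. Put $k(p)=\sum T_{e,f,g}^2D_fD_g$, summed over sets $\{f,g\}$ of free pairs forming a triangle with $e$. The bounds above give $k=O(1/n)$ and $\dot k=O(n^{-2})$.

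*The first term.* By stationarity, $\dot\phi=T_e$. Therefore

$$\ddot\phi=J_{e\cdot}RDJ_{\cdot e}=O(1/n),\qquad \phi'''=\sum_{f\ne e}T_{e,f}\ddot P_f+\sum_{f,g\ne e}T_{e,f,g}\dot P_f\dot P_g=O(n^{-2}).$$

*The determinant.* The matrices $A,\dot A,\ddot A$ have zero diagonal, and

$$\dot A_{fg}=O(w(e,f,g)),\qquad \ddot A_{fg}=O(w(e,f,g)/n).$$

All entries of $R-I=AR$ are $O(1/n)$. Hence $\dot\ell=\frac12\operatorname{tr}(R\dot A)=O(1/n)$, and

$$\ddot\ell=\tfrac12\operatorname{tr}(R\ddot A)+\tfrac12\operatorname{tr}(R\dot AR\dot A)=\tfrac12\operatorname{tr}(R\dot AR\dot A)+O(n^{-2}).$$

Write $\dot A=A_1+A_2$, where $A_1$ keeps the entries for which $e,f,g$ form a triangle. Each row of $A_1$ has at most one nonzero entry, and this entry equals $D_fT_{e,f,g}+O(n^{-2})$. The entries of $A_2$ are $O(n^{-2})$. Both matrices have entrywise $\ell^1$ norm $O(1)$, and $R$ has bounded absolute row and column sums.

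Deleting $A_2$, and then replacing $R$ by $I$, therefore changes the trace by $O(n^{-2})$. It follows that

$$\ddot\ell=\tfrac12\operatorname{tr}A_1^2+O(n^{-2})=k+O(n^{-2}).$$

*The triangles.* For a triangle $\tau$ not containing $e$, we have $w(\tau,e)\le n^{-2}$. The first two derivatives of its summand are thus $O(w(\tau,e)/n)$ and $O(w(\tau,e)/n^2)$. Summing gives $\dot\Theta=O(1/n)$ and $\ddot\Theta=O(n^{-2})$.

*Conclusion.* Put $a=(\dot\ell+\dot\Theta)(p_*)$ and $b=(\ddot\phi+k)(p_*)$, both of which are $O(1/n)$. Put $v_*=p_*(1-p_*)$. By the Schur complement formula, the value of the parent is

$$\Psi=(\phi+\ell+\Theta)(p_*)+h(p_*)-\tfrac12\log\big(1-v_*\ddot\phi(p_*)\big)+\tfrac12v_*k(p_*).$$

Since $\sigma(\dot\phi(p_*))=p_*$, Taylor's theorem gives, for $s\in\{0,1\}$,

$$e^{\Psi_s-\Psi}=p_*^s(1-p_*)^{1-s}\Big[1+a(s-p_*)+\tfrac b2\big((s-p_*)^2-v_*\big)+O(n^{-2})\Big].$$

The two middle terms have mean zero under the Bernoulli law. This proves the first claim.

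For the second claim, $\mathbb E s=p_*+O(1/n)$, and $P(s)-P(p_*)=(s-p_*)\dot P(p_*)+O(1/n)$ in $\ell^1$. ∎

Solutions maximize a strongly concave function over a convex set with an efficient membership test. This set contains a ball of constant radius with a known centre. At the root, put $1/2$ on the free pairs; at a child, use the free coordinates of the parent's solution. The ellipsoid method [12] therefore computes solutions and values to any inverse polynomial accuracy in polynomial time.

**The sequential sampler.** Start at the root of $x$. At each state, compute $[P]$ to within $\eta/100$, and abort if the result exceeds $0.4\eta$. Otherwise choose a child with probability proportional to $e^{\Psi_s}$, rounded to a rational with error $O(n^{-3})$. Let $Q_x(G)$ be the probability of outputting $G$. When $G$ is output, this is a known product of rationals.

**Proposition 11.** *For every label $x$, the sampler aborts with probability $o(1)$. Every graph compatible with $x$ has $Q_x(G)>0$. Whenever $Q_x(G)>0$,*

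$$Q_x(G)=\exp\big(H_x(G)-\Psi(x)+O(1)\big),$$

*where $\Psi(x)$ is the value of the root.*

*Proof.* The formula follows by telescoping Lemma 10 over at most $n^2$ steps. Lemma 8 shows that the path to a compatible graph never aborts.

Let $P^t$ be the solution after $t$ steps, stopped at an abort. For $f,g\in\{\pm1\}^n$, the process $f^\top P^tg$ has increments $O(1)$ with conditional means $O(1/n)$. By Azuma's inequality and a union bound, $|f^\top(P^t-P^0)g|\le n^{7/4}$ for all $t,f,g$, except with probability $4^ne^{-\Omega(n^{3/2})}$. On this event the cut bound gives $[P^t]\le\eta/4+\sqrt K n^{-1/16}$, so the sampler does not abort. ∎

## 6. Choosing the label

There are exponentially many labels. We show that $\Psi(x)$ is determined, up to $O(1)$, by a few power sums. Truncating the Taylor series of a holomorphic free energy is an idea from Barvinok's method [4].

**Lemma 12.** *There is $\rho>0$ with the following property. Fix $S$ and the values on the pairs meeting it, and let $y^0$ satisfy the conditions of Lemma 8. Then the root value extends holomorphically to $\|y-y^0\|_\infty<\rho n$, and is $O(n^2)$ there.*

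*Proof.* Write $P_f=\sigma(\xi_f)$, so that the equations become $\xi-\nabla H_x(\sigma(\xi))=0$. As a function of $(\xi,y/n)$, the left side is holomorphic and bounded in sup norm, on a sup-norm ball of fixed radius about the real solution. Its derivative in $\xi$ at the centre is $I-JD$, whose inverse is bounded on $\ell^\infty$ by Lemma 9.

Cauchy's estimates and the contraction principle give a holomorphic solution with $\|\xi(y)-\xi(y^0)\|_\infty=O(\rho)$. For real $y$, it is real and has $[P]<\eta$, so it is the solution of the root.

The entropy $h(\sigma(\xi))=\log(1+e^\xi)-\xi\sigma(\xi)$ is holomorphic near the real axis. The matrix $DJ$ changes by $O(\rho)$ as an operator on $\ell^\infty$. So for small $\rho$ the change in $\log\det(I-DJ)$ is given by a convergent logarithmic series. Each term of $\Psi$ is $O(n^2)$. ∎

Decrease $\rho$ so that $\|y-y^0\|_\infty\le\rho n$ implies $\|Y-Y^0\|_F\le\varepsilon n$. With $\alpha$ from Proposition 5, put

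$$\ell_1=\lceil n^{1-\alpha}\rceil,\quad q_1=\lceil3/\alpha\rceil,\qquad \ell_2=\lfloor\rho n/2\rfloor,\quad q_2=\lceil3\log_2n\rceil.$$

Let $\mathcal X_1$ consist of the labels whose vectors $y_v=(y_{va})_a$ occupy at most $L'$ cells of the grid of side $\ell_1$. Here $L'$ is a large constant. Let $\mathcal X_2$ consist of the other labels. Put

$$M_i=\sum_{x\in\mathcal X_i}\ \sum_{G\text{ extending }x}e^{H_x(G)}/N_x.$$

**Lemma 13.** *$M_1=O(n^m)Z$ and $M_2\le e^{-\Omega(n^{1/3})}Z$.*

*Proof.* Fix $S$ and $G$. The arrays $y$ within $n^{2/3}$ of $(d_{va}(G))$ in sup norm contribute at most $e^{H(G)}$. The other arrays contribute at most $e^{H(G)-\Omega(n^{1/3})}$. There are $O(n^m)$ sets $S$, which proves the first bound.

For $v\notin S$, the colours of the other vertices do not depend on the pairs at $v$. So (6) gives $|d_{va}(G)-\sum_{w\in C_a}p_{vw}|\le n^{2/3}$ for all $S,v,a$, with probability $1-e^{-\Omega(n^{1/3})}$. Suppose this event and the event of Proposition 5 both hold. Then, for every array within $n^{2/3}$ of the degrees, the vectors $y_v$ lie in $L$ sets of diameter $O(n^{1-\alpha})$. They occupy at most $L'$ cells, which proves the second bound. ∎

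Fix $i\in\{1,2\}$. Let $y_v^0$ be the lower corner of the cell of side $\ell_i$ that contains $y_v$. The *type* of $v\notin S$ is its colour together with $y_v^0$. The *signature* of a label records:

- $S$, the graph on $S$, and the set of colours whose classes are large;
- for each occupied type and each multi-index $\gamma$ with $0\le|\gamma|\le q_i$, the power sum $\sum(y_v-y_v^0)^\gamma$ over the vertices of that type;
- the list of occupied cells of side $\ell_1$, or the symbol "overflow" if there are more than $L'$.

**Lemma 14.** *Labels with the same signature have the same $N_x$, and their root values differ by $O(1)$.*

*Proof.* The two labels have equally many vertices of each type. Permuting the vertices outside $S$ within intervals preserves $N_x$ and the root value. So we may assume that each vertex has the same type in both labels. They then share the corner array $y^0$, which satisfies the conditions of Lemma 8.

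Expand $\Psi$ about $y^0$. By Lemma 12 and Cauchy's estimates, the homogeneous part of degree $j$ is at most $Cn^2(\ell_i/(\rho n))^j$ at either label. The parts of degree above $q_i$ therefore sum to $O(1)$.

By uniqueness of solutions, the remaining polynomial is invariant under permutations of vertices of the same type. It is thus a linear combination of orbit sums of monomials. By inclusion–exclusion over coincidences of indices, each orbit sum is a polynomial in the recorded power sums. ∎

**Computing the tables.** For $i=1$, a signature without overflow consists of $O(1)$ integers of size $n^{O(1)}$. There are polynomially many such signatures. For $i=2$, there are $O(1)$ possible types and $(\log n)^{O(1)}$ power sums, each of size $n^{O(\log n)}$. So there are $\exp((\log n)^{O(1)})$ signatures.

Count the labels of each signature by dynamic programming. Fix the first item of the signature. Then process the vertices outside $S$ in turn, choosing the neighbourhood in $S$ and the vector $y_v$, and store the number of choices that give each partial signature. For $i=1$, discard a partial signature as soon as it overflows. For $i=2$, keep only the final signatures that overflow.

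At the end, discard the signatures that have the wrong set of large colours or that violate $\|(I-\Pi)Y\|_F\le4\varepsilon n$. Both conditions are determined by the power sums of degree at most two.

Tracing the table backwards yields a representative of any signature, or a uniformly random label with that signature. Give each signature a rational weight within a constant factor of its count times the value of $e^{\Psi}/N_x$ at its representative. Let $\hat Z_i$ be the total weight.

Choose a signature in proportion to its weight, then a uniform label $x$ with that signature, and then run the sequential sampler. By Lemma 14 and Proposition 11, the probability $Q_i(x,G)$ of outputting $(x,G)$ is a known rational, and

$$Q_i(x,G)\asymp\frac{e^{H_x(G)}}{N_x\hat Z_i}\tag{11}$$

whenever it is positive. It is positive for every compatible pair with $x\in\mathcal X_i$. The abort probability is $o(1)$, so summing (11) gives

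$$\hat Z_i=O(M_i).\tag{12}$$

This procedure takes polynomial time for $i=1$, and time $\exp((\log n)^{O(1)})$ for $i=2$. If $\mathcal X_i$ is empty, put $\hat Z_i=0$ and abort.

### Proof of Theorem A

Put $\varpi_2=2^{-\lceil n^{1/4}\rceil}$ and $\varpi_1=1-\varpi_2$. A *trial* chooses $i$ with probability $\varpi_i$ and runs procedure $i$, including the construction of its table. Its expected cost is polynomial, because $\varpi_2\exp((\log n)^{O(1)})=o(1)$.

If the trial outputs a compatible pair $(x,G)$, give it the weight

$$\mathsf w=\frac{e^{H_x(G)}}{N_x\,\varpi_i\,Q_i(x,G)}.$$

Otherwise put $\mathsf w=0$. By (8), for every graph $G_0$,

$$\mathbb E\big[\mathsf w\,\mathbf 1\{G=G_0\}\big]=e^{H(G_0)}.\tag{13}$$

In particular, $\mathbb E\,\mathsf w=Z$.

By (11), $\mathsf w\le C\max(\hat Z_1,\hat Z_2/\varpi_2)$. By (12) and Lemma 13, $\hat Z_2/\varpi_2=o(Z)$ and $\hat Z_1=O(n^m)Z$. Taking expectations in the bound on $\mathsf w$ shows that $Z=O(\hat Z_1)$. Hence, for large $n$,

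$$0\le\mathsf w\le n\hat Z_1=O(n^{m+1})Z.$$

**Exact sampling.** Repeat trials, accepting each with probability $\mathsf w/(n\hat Z_1)$. By (13), the accepted graph has law exactly $\pi$. The expected number of trials is $O(n^{m+1})$, so the expected total time is polynomial by Wald's identity.

The acceptance probability is an explicit expression in rationals and exponentials of rationals. Its coin can be tossed exactly, in expected polynomial time, by comparing successive approximations with the bits of a uniform random number.

**Approximate counting.** We have $\operatorname{Var}\mathsf w=O(n^{m+1})Z^2$. By Chebyshev's inequality, the average of $O(n^{m+1}\delta^{-2})$ independent weights is within $\delta Z/2$ of $Z$ with probability at least $7/8$. Evaluate the weights to relative error $\delta/4$. Stopping the computation at eight times a polynomial bound on its expected running time loses probability at most $1/8$. ∎
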